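\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\mh}{\widehat{\mu}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

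\begin{document}

\title[Spectra of self-similar measures with integer digits]{Spectra of self-similar measures with integer digits and the modified {\L}aba--Wang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A80, 42A65; Secondary 11B85}

\begin{abstract}
Let $\mu_{N,\D}$ be the self-similar measure with ratio $1/N$, equal weights and digit set $\D\subset\Z$. An, Fu and Jiang determined which self-replicating sets attached to a product-form Hadamard triple are spectra of $\mu_{N,\D}$. We solve this problem for every integer digit set and every self-replicating subset of $\R$, with no Hadamard hypothesis. We then give a finite necessary and sufficient condition for $\mu_{N,\D}$ to be spectral, and show that it has an automatic spectrum whenever it has a spectrum. Finally, we construct a measure with $60$ digits which has a self-replicating spectrum, although no rescaled iterate of its digit set is of product form. This disproves the modified {\L}aba--Wang conjecture.
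\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Write $e(x)=e^{2\pi ix}$, and let $\mu$ be a Borel probability measure on $\R$. A set $\La\subset\R$ is \emph{orthogonal} for $\mu$ if the functions $e(\la x)$, $\la\in\La$, are orthonormal in $L^2(\mu)$. If they form a basis, $\La$ is a \emph{spectrum} and $\mu$ is a \emph{spectral measure}. The subject goes back to Fuglede's work on spectral sets and tilings \cite{Fug}. The first singular continuous example is due to Jorgensen and Pedersen \cite{JP}.

Let $N\ge2$ be an integer and let $\D\subset\Z$ have $m\ge 2$ elements. The \emph{self-similar measure} of the maps $x\mapsto N^{-1}(x+d)$, $d\in\D$, with equal weights, is the weak limit
$$\mu_{N,\D}=\lim_{k\to\infty}\mu_k,\qquad \mu_k=\delta_{\D/N}*\cdots*\delta_{\D/N^k},$$
where $\delta_E$ is the uniform probability measure on a finite set $E$. For a finite set $\LL\subset\R$, a nonempty set $\La\subset\R$ is \emph{self-replicating} with respect to $(N,\LL)$ if $\La=\LL+N\La$. A \emph{cycle point} for $\LL$ is the fixed point of a finite composition of the maps $\phi_\ell(\xi)=N^{-1}(\xi+\ell)$, $\ell\in\LL$. We write
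$$\D_k=\D+N\D+\cdots+N^{k-1}\D,\qquad \LL_k=\LL+N\LL+\cdots+N^{k-1}\LL .$$

If $\LL\subset\Z$ is a spectrum of $\delta_{\D/N}$, then $(N,\D,\LL)$ is a \emph{Hadamard triple}. {\L}aba and Wang \cite{LW} proved that $\mu_{N,\D}$ is then spectral, and that cycle points are the only obstruction to completeness of $\bigcup_k\LL_k$ when $0\in\LL$. Dutkay and Jorgensen \cite{DJ} and Dutkay and Lai \cite{DL17} described the spectrum generated by the cycles. An and Lai obtained spectrality for a larger class.

\begin{defi}[\cite{AL}]\label{def.pf}
$(N,\D,\LL'\oplus\LL'')$ is a \emph{product-form Hadamard triple} if
$$\D=\bigcup_{a\in\A}(a+N^r\B_a)$$
for some $r\ge1$, where $(N,\A,\LL')$, $(N,\B_a,\LL'')$ and $(N,\A\oplus\B_a,\LL'\oplus\LL'')$ are Hadamard triples for every $a\in\A$.
\end{defi}

An, Fu and Jiang \cite[Theorem 1.2]{AFJ} recently extended the cycle criterion to these triples. Take $r=1$, normalize the triple, and let $\La\subset N^{-1}\Z$ be self-replicating with respect to $(N,\LL'\oplus N^{-1}\LL'')$. They proved that $\La$ is a spectrum exactly when $\LL'+N\La$ contains $-\xi$ for every integral cycle point $\xi$ for $\LL'\oplus\LL''$. Their proof uses a transfer operator built from the product form.

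It has been conjectured that product forms account for all spectral examples.

\begin{conjecture}[The modified {\L}aba--Wang conjecture \cite{AHL}]\label{conj}
Let $0\in\D\subset\Z_{\ge0}$ and $0<\rho<1$. If a self-similar measure of the maps $x\mapsto\rho(x+d)$, $d\in\D$, is spectral, then
\begin{enumerate}
\item[(i)] its weights are equal;
\item[(ii)] $\rho=1/N$ for an integer $N$;
\item[(iii)] for some $\alpha>0$ and $k\ge1$, the pair $(N^k,\alpha\D_k)$ belongs to a product-form Hadamard triple.
\end{enumerate}
\end{conjecture}

Deng and Chen \cite{DC} proved (i). Lu \cite{Lu} proved (ii), after a partial result of An and Wang \cite{AW}. Part (iii) holds for at most four digits \cite{AHL}, and Liu, Wang and Zheng \cite{LWZ} classified the spectral measures whose digit set is a direct sum $\{0,\dots,p-1\}\oplus t\{0,\dots,q-1\}$. Two problems remain.

\begin{problem}\label{p1}
For an arbitrary $\D\subset\Z$, which self-replicating sets are spectra of $\mu_{N,\D}$?
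\end{problem}

\begin{problem}\label{p2}
For which $\D\subset\Z$ is $\mu_{N,\D}$ spectral? Is a product form necessary?
\end{problem}

\subsection{Main results}
Translating and dilating $\D$ only dilates the spectra. We therefore assume that
$$0\in\D,\qquad \gcd(\D)=1,$$
and write $\mu=\mu_{N,\D}$. Orthogonality refers to $\mu$ unless another measure is named. In place of a unitary matrix we use a rank condition.

\begin{defi}
A set $\La\subset\R$ is \emph{$k$-full} if the matrix
$$\Big(e\big(\la(d_1N^{-1}+\cdots+d_kN^{-k})\big)\Big)_{\la\in\La,\ (d_1,\dots,d_k)\in\D^k}$$
has rank $m^k$. It is \emph{full} if it is $k$-full for every $k$.
\end{defi}

Our first theorem solves Problem \ref{p1}.

\begin{theo}\label{th.sr}
Let $\LL\subset\R$ be any finite set and let $\La=\LL+N\La$ be self-replicating. The following are equivalent:
\begin{enumerate}
\item[(i)] $\La$ is a spectrum of $\mu_{N,\D}$;
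\item[(ii)] $\La$ is orthogonal and full, and $-\xi\in\La$ for every cycle point $\xi$ for $\LL$ such that $-\xi\in\La+\Z$;
\item[(iii)] $\La$ is a maximal orthogonal set and is full.
\end{enumerate}
\end{theo}

In the setting of \cite{AFJ}, orthogonality and fullness always hold, and (ii) reduces to the criterion recalled above (Example \ref{ex.afj}).

The theorem holds for a wider class of sets. The \emph{sections} and the \emph{closure} of $\La\subset\R$ are
$$\La_{k,a}=\{n\in\Z: a+N^kn\in\La\}\quad(k\ge0,\ a\in[0,N^k)),\qquad \overline\La=\bigcap_{k\ge0}(\La+N^k\Z).$$
We call $\La$ \emph{closed} if $\overline\La=\La$. We call it \emph{automatic} if it meets finitely many cosets of $\Z$ and has finitely many distinct sections. This is the finite-kernel definition of automatic sequences \cite{AS}.

\begin{theo}\label{th.aut}
An automatic set is a spectrum of $\mu_{N,\D}$ if and only if it is orthogonal, full and closed. If $\La$ is automatic, orthogonal and full, then $\overline\La$ is the only spectrum containing $\La$.
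\end{theo}

Automatic sets suffice to detect spectrality, and this gives a finite answer to the first part of Problem \ref{p2}.

\begin{theo}\label{th.fin}
There is an integer $K$, computable from $N$ and $\D$, such that the following are equivalent:
\begin{enumerate}
\item[(i)] $\mu_{N,\D}$ is a spectral measure;
\item[(ii)] there is an orthogonal $K$-full set with $m^K$ elements;
\item[(iii)] $\mu_{N,\D}$ has an automatic spectrum.
\end{enumerate}
Condition {\rm(ii)} can be decided in finitely many steps.
\end{theo}

Together with \cite{DC,Lu}, this characterizes spectrality for all the measures in Conjecture \ref{conj}. It also shows that one finite convolution can certify spectrality.

\begin{coro}\label{coro}
If $\mu_k$ is a spectral measure for some $k\ge K$, then so is $\mu_{N,\D}$.
\end{coro}

The second part of Problem \ref{p2} has a negative answer. Write $[p]=\{0,1,\dots,p-1\}$.

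\begin{theo}\label{th.ex}
Let $N=30^3$ and $\D=\E_0\cup(1+\E_1)$, where
\begin{align*}
\E_0&=2^53^15^6\,[2]+2^63^25^6\,[3]+2^13^65^2\,[5],\\
\E_1&=2^53^65^6\,[2]+2^63^25^1\,[3]+2^63^65^2\,[5].
\end{align*}
Then $\mu_{N,\D}$ has a self-replicating spectrum. However, there are no $k\ge1$ and real $\alpha\ne0$, $\beta$ for which $(N^k,\alpha\D_k+\beta)$ belongs to a product-form Hadamard triple. Hence Conjecture \ref{conj}{\rm(iii)} is false.
\end{theo}

In particular, Theorem \ref{th.sr} covers spectra that the earlier criteria do not reach, even after scaling and iteration. Our value of $K$ is very large, and we do not obtain a description of the spectral digit sets by cyclotomic factors. Non-integer digits are not treated.

Section \ref{sec2} shows that every spectrum is full, and that in an orthogonal full set each orthogonality relation is witnessed within a bounded number of scales. This replaces the Hadamard hypothesis. Theorems \ref{th.sr}, \ref{th.aut} and \ref{th.fin} are proved in Section \ref{sec3}. Section \ref{sec4} contains examples and the proof of Theorem \ref{th.ex}.

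\section{Preliminaries}\label{sec2}

\subsection{Notation and known results}
Put $\mh(\xi)=\int e(-\xi x)\,d\mu(x)$ and $M_\D(\xi)=m^{-1}\sum_{d\in\D}e(-d\xi)$. Then $\mh_k(\xi)=\prod_{j=1}^kM_\D(\xi/N^j)$ has period $N^k$, and
\begin{equation}\label{eq.prod}
\mh(\xi+N^kn)=\mh_k(\xi)\,\mh(\xi/N^k+n),\qquad n\in\Z .
\end{equation}
In particular $\mh(N^kn)=\mh(n)$, so sections of orthogonal sets are orthogonal. By our normalization, $|M_\D(\xi)|=1$ only for $\xi\in\Z$.

Let $\Theta$ be the finite set of zeros of $M_\D$ in $[0,1)$. A real number $\delta$ is a zero of $\mh$ exactly when $\delta\in N^j(\Theta+\Z)$ for some $j\ge1$. We call any such $j$ a \emph{level} of $\delta$. Then $\mh_k(\delta)=0$ for all $k\ge j$.

As in \cite{JP}, set $Q_\La(\xi)=\sum_{\la\in\La}|\mh(\xi+\la)|^2$. If $\La$ is orthogonal, then $Q_\La\le1$ by Bessel's inequality. If moreover $Q_\La=1$ on $[0,1]$, then $\La$ is a spectrum. Indeed, if $f\in L^2(\mu)$ is orthogonal to all $e(\la x)$, then the entire function $\widehat{f\mu}$ vanishes on $[-1,0]$, so $f=0$.

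Let $H_k=\ell^2(\D^k)$, so that $H_{k+n}=H_k\otimes H_n$. For $\mathbf d\in\D^k$ put $x(\mathbf d)=\sum_jd_jN^{-j}$, and define the unit vectors
$$u_k(\xi)=m^{-k/2}\big(e(\xi x(\mathbf d))\big)_{\mathbf d\in\D^k}\in H_k .$$
The map $u_k$ has period $N^k$, and
\begin{equation}\label{eq.u}
\begin{gathered}
\langle u_k(\xi),u_k(\eta)\rangle=\mh_k(\eta-\xi),\qquad u_{k+n}(\xi)=u_k(\xi)\otimes u_n(\xi/N^k),\\
u_k(\xi+t)=U_k(t)u_k(\xi),
\end{gathered}
\end{equation}
where $U_k(t)$ is a diagonal unitary matrix. For $S\subset\R$ let $V_k(S)$ be the span of $u_k(S)$. Thus $S$ is $k$-full if and only if $V_k(S)=H_k$. Since
\begin{equation}\label{eq.incl}
V_{k+n}(S)\subset V_k(S)\otimes H_n,
\end{equation}
a $(k+n)$-full set is $k$-full.

\subsection{Necessary conditions}
The absence of overlaps in the next proof also follows from \cite{DC}. We include a short argument based on the translation idea of Dutkay and Lai \cite{DL14}.

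\begin{lem}\label{lem.full}
Every spectrum $\La$ of $\mu$ is full.
\end{lem}

\begin{proof}
Fix $k$. Let $\kappa_x$ be the image of $\mu$ under $t\mapsto x+N^{-k}t$. Then $\mu=\sum_xp_x\kappa_x$, where $x$ runs over the atoms of $\mu_k$ and $p_x=\mu_k(\{x\})$. The density $f_x=d\kappa_x/d\mu$ is at most $1/p_x$, so $\|f_x\|^2=\int f_x\,d\kappa_x\le1/p_x$. By Parseval's identity,
$$\|f_x\|^2=\sum_{\la\in\La}|\mh(\la/N^k)|^2$$
does not depend on $x$.

Let $x_0$ be the least atom. Then $\kappa_{x_0}$ is carried by an interval $J$ of length $O(N^{-k})$ at the left end of the support of $\mu$. If $\sum_j d_jN^{-j}\in J$, then $d_j=\min\D$ for all $j\le k-O(1)$. Hence $\mu(J)\le Cm^{-k}$, with $C$ independent of $k$. By Cauchy--Schwarz, $1\le\mu(J)\|f_{x_0}\|^2$. Thus $p_x\le Cm^{-k}$ for every $k$ and $x$. If two words of length $k$ gave the same atom, then $\mu_{nk}$ would have an atom of mass at least $2^nm^{-nk}$ for every $n$. This is impossible, so the points $x(\mathbf d)$ are distinct.

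Now let $w\in H_k$ be orthogonal to $V_k(\La)$. The measure $\nu=\sum_{\mathbf d}w(\mathbf d)\kappa_{x(\mathbf d)}$ has a bounded density with respect to $\mu$, and
$$\widehat\nu(\xi)=m^{k/2}\langle w,u_k(\xi)\rangle\,\mh(\xi/N^k)$$
vanishes on $\La$. So $\nu=0$, and $\langle w,u_k(\xi)\rangle=0$ for $\xi$ near $0$. As the $x(\mathbf d)$ are distinct, $w=0$.
\end{proof}

Irrational zeros of $M_\D$, and rational zeros whose denominators divide no power of $N$, could produce non-integer differences at arbitrarily high levels. The next proposition shows that a bounded level always suffices. Its first step is a uniform version, for full sets, of a partition lemma of Lu \cite[Lemma 3.1]{Lu}.

\begin{prop}\label{prop.sep}
There are integers $K_0\ge c\ge1$, computable from $N$ and $\D$, with the following properties.
\begin{enumerate}
\item[(i)] If $n\in\Z\setminus N\Z$ and $\mh(n)=0$, then $\mh_c(n)=0$.
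\item[(ii)] If $\La$ is orthogonal and $K_0$-full, then $\mh_c(\la-\la')=0$ for all $\la,\la'\in\La$ with $\la-\la'\notin\Z$. In particular, $\La$ meets at most $m^c$ cosets of $\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: irrational differences.}
When $e(\delta)$ is algebraic, let $\|\delta\|$ be its absolute logarithmic Weil height. We use the standard facts \cite[Section 1.5]{BG} that $\|\cdot\|$ is subadditive, that $\|n\delta\|=|n|\|\delta\|$ for $n\in\Z$, and that $\|\delta\|=0$ exactly when $\delta\in\Q$. Choose $0<\alpha\le\beta$ with $\alpha\le\|\theta\|\le\beta$ for all irrational $\theta\in\Theta$. An irrational zero $\delta$ of level $j$ then satisfies $\alpha N^j\le\|\delta\|\le\beta N^j$. Choose positive integers $h,k_1$ with
$$N^h\ge2\beta/\alpha,\qquad m^{k_1}>2(h+1)\#\Theta .$$

We claim that if $\La$ is orthogonal and $k_1$-full, then all levels of its irrational differences are less than $k_1+h$. If not, pass to a finite $k_1$-full subset that still violates the claim. In this subset choose an irrational difference $\la_1-\la_2$ of the greatest level $j\ge k_1+h$. For each $\la$ in the subset, one of $\la-\la_1$, $\la-\la_2$ has height at least $\alpha N^j/2$. That difference is irrational and has a level $j'\in[j-h,j]$, so $\la\in\{\la_1,\la_2\}+N^{j'}\Theta+N^{k_1}\Z$. Hence the subset has at most $2(h+1)\#\Theta$ residues modulo $N^{k_1}$. This contradicts $k_1$-fullness.

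\emph{Step 2: clusters.}
Write a common denominator of $\Theta\cap\Q$ as $q'q$, where $q'$ divides a power of $N$ and $\gcd(q,N)=1$. Choose $c_0\ge k_1+h$ with $q'\mid N^{c_0}$. A rational zero of level at least $j+c_0$ lies in $N^jq^{-1}\Z$. Since $\Z\cap N^jq^{-1}\Z=N^j\Z$, the case $j=1$ proves (i) for every $c\ge c_0$.

Let $\La$ be orthogonal and $k_1$-full. Call its classes modulo $N^jq^{-1}\Z$ the \emph{$j$-clusters}. By Step 1 and the preceding paragraph,
\begin{equation}\label{eq.cl}
V_{j+c_0}(E)\perp V_{j+c_0}(E')\quad\text{for distinct $j$-clusters }E,E'.
\end{equation}
Choose $0<\tau<1$ with $|M_\D(i/q)|\le\tau$ for $0<i<q$. If $\delta\in N^jq^{-1}\Z\setminus\Z$, then each of $\delta/N,\dots,\delta/N^j$ lies in $q^{-1}\Z\setminus\Z$. Therefore
\begin{equation}\label{eq.tau}
|\mh_j(\delta)|\le\tau^j,\qquad\delta\in N^jq^{-1}\Z\setminus\Z .
\end{equation}
Fix $k$ with $q\tau^k<1$, and put $c=k+c_0$. The periodic function $\mh_c$ takes finitely many values on $q^{-1}\Z$. Choose $K_0\ge c$ so that $\tau^{K_0-c_0}$ is smaller than the modulus of each nonzero one.

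\emph{Step 3: differences inside a cluster.}
Suppose that $\La$ is $K_0$-full, and partition it into classes $S$ modulo $N^k\Z$. We first show that the sum of the spaces $V_c(S)$ is direct. Distinct $k$-clusters give orthogonal spaces by \eqref{eq.cl}. One $k$-cluster contains at most $q$ classes, and $V_c(S)\subset u_k(\la_S)\otimes H_{c_0}$ for any $\la_S\in S$. By \eqref{eq.tau}, the Gram matrix of these vectors $u_k(\la_S)$ is strictly diagonally dominant, so they are linearly independent. This proves directness. Now
$$H_{K_0}=\sum_SV_{K_0}(S)\subset\bigoplus_SV_c(S)\otimes H_{K_0-c},$$
and therefore
\begin{equation}\label{eq.split}
V_{K_0}(S)=V_c(S)\otimes H_{K_0-c}\quad\text{for every }S.
\end{equation}

Let $S\ne S'$ lie in one $k$-cluster, and put $j=K_0-c_0\ge k$. For a $j$-cluster $E$, each of $S\cap E$ and $S'\cap E$ lies in a single class modulo $N^j\Z$. By \eqref{eq.u} and \eqref{eq.tau},
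\begin{equation}\label{eq.angle}
|\langle f,f'\rangle|\le\tau^j\|f\|\,\|f'\|
\end{equation}
for $f\in V_{K_0}(S\cap E)$ and $f'\in V_{K_0}(S'\cap E)$. By \eqref{eq.cl} and Cauchy--Schwarz, \eqref{eq.angle} holds for all $f\in V_{K_0}(S)$ and $f'\in V_{K_0}(S')$. Given $\la\in S$ and $\la'\in S'$, \eqref{eq.split} allows us to take $f=u_c(\la)\otimes w$ and $f'=u_c(\la')\otimes w$, with $w$ a unit vector. Hence $|\mh_c(\la-\la')|\le\tau^{K_0-c_0}$, and so $\mh_c(\la-\la')=0$ by the choice of $K_0$.

Together with \eqref{eq.cl} for $j=k$, this proves the first assertion of (ii). Representatives of distinct cosets give orthonormal vectors in $H_c$, which proves the second.
\end{proof}

\subsection{Sections and closure}
Fix $c$ and $K_0$ as above. Call $\La$ \emph{separated} if, for all $k\ge0$ and $\la,\la'\in\La$,
$$\la-\la'\notin N^k\Z\quad\Longrightarrow\quad\mh_{k+c}(\la-\la')=0 .$$
Separated sets are orthogonal. Conversely, suppose that $\mh(N^jn)=0$ with $n\in\Z\setminus N\Z$. Then $\mh_{j+c}(N^jn)=\mh_c(n)=0$ by Proposition \ref{prop.sep}(i). Hence \emph{orthogonal subsets of $\Z$, and orthogonal $K_0$-full subsets of $\R$, are separated.}

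Let $T_n(S,\xi)\in[0,1]$ be the squared norm of the orthogonal projection of $u_n(-\xi)$ onto $V_n(S)$. It is continuous in $\xi$.

\begin{lem}\label{lem.dec}
Let $\La$ be separated, $k\ge0$, $n\ge c$ and $\xi\in\R$. With sums over those $a\in[0,N^k)$ for which $\La_{k,a}\ne\emptyset$,
\begin{gather}
\dim V_{k+n}(\La)=\sum_a\dim V_n(\La_{k,a}),\label{eq.dim}\\
T_{k+n}(\La,\xi)=\sum_a|\mh_k(\xi+a)|^2\,T_n\Big(\La_{k,a},\frac{\xi+a}{N^k}\Big),\label{eq.T}\\
\sum_a|\mh_k(\xi+a)|^2\le m^c.\label{eq.bessel}
\end{gather}
\end{lem}

\begin{proof}
By separation and \eqref{eq.u}, $V_{k+n}(\La)$ is the orthogonal sum of the spaces
$$u_k(a)\otimes U_n(a/N^k)V_n(\La_{k,a}).$$
This gives \eqref{eq.dim} and \eqref{eq.T}. Next choose $\la_a\in\La\cap(a+N^k\Z)$. The vectors $u_{k+c}(\la_a)$ are orthonormal. Their projections onto the $m^c$-dimensional space $u_k(-\xi)\otimes H_c$ have squared norms $|\mh_k(\xi+a)|^2$. This gives \eqref{eq.bessel}.
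\end{proof}

\begin{lem}\label{lem.clos}
If $\La$ is separated, then $\overline\La$ is orthogonal. If $\La$ is automatic, then so is $\overline\La$. Sections of closed sets are closed.
\end{lem}

\begin{proof}
Let $x\ne x'$ be in $\overline\La$. Choose $k$ with $x-x'\notin N^k\Z$, and $\la,\la'\in\La$ congruent to $x,x'$ modulo $N^{k+c}$. Then $\mh_{k+c}(x-x')=\mh_{k+c}(\la-\la')=0$. The other assertions follow from $\overline\La\subset\La+\Z$ and $(\overline\La)_{k,a}=\overline{\La_{k,a}}$, both immediate from the definitions.
\end{proof}

\begin{lem}\label{lem.aut}
Suppose that $\La^1,\dots,\La^s\subset\R$ each meet finitely many cosets of $\Z$, and that $\La^i=\bigcup_j(\LL^{ij}+N\La^j)$ for finite, possibly empty, sets $\LL^{ij}\subset\R$. Then each $\La^i$ is automatic.
\end{lem}

\begin{proof}
After $k$ iterations, $\La^i$ is a union of sets $\ell+N^k\La^j$ with $|\ell|\le CN^k$, where $C$ does not depend on $k$. So $\La^i_{k,a}$ is a union of sets $\Z\cap(t+\La^j)$ with $|t|\le C+1$. Such a set is empty unless $t\in\Z-\La^j$, which leaves finitely many $t$.
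\end{proof}

\begin{lem}\label{lem.cyc}
Suppose that $\La=\LL+N\La$ meets finitely many cosets of $\Z$. Then $\overline\La=\LL+N\overline\La$. Moreover, $\La$ is closed if and only if $-\xi\in\La$ for every cycle point $\xi$ for $\LL$ with $-\xi\in\La+\Z$.
\end{lem}

\begin{proof}
We have $\La+N^{k+1}\Z=\LL+N(\La+N^k\Z)$. These sets decrease with $k$ and $\LL$ is finite, so $\overline\La=\LL+N\overline\La$.

Assume the cycle condition and let $x_0\in\overline\La$. Write $x_j=\ell_j+Nx_{j+1}$ with $\ell_j\in\LL$ and $x_{j+1}\in\overline\La$, that is, $-x_{j+1}=\phi_{\ell_j}(-x_j)$. The sequence $(x_j)$ is bounded and lies in $\La+\Z$, so some value $x_j$ recurs. Then $-x_j$ is a cycle point. Hence $x_j\in\La$, and so $x_0\in\La$.

Conversely, let $\xi$ be a cycle point with $-\xi=\la+z$, $\la\in\La$, $z\in\Z$. For arbitrarily large $k$ there is $\ell\in\LL_k$ with
$$-\xi=\ell+N^k(-\xi)=(\ell+N^k\la)+N^kz\in\La+N^k\Z .$$
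Thus $-\xi\in\overline\La$.
\end{proof}

\section{Proof of Theorems \ref{th.sr}, \ref{th.aut} and \ref{th.fin}}\label{sec3}

\subsection{Proof of Theorem \ref{th.aut}}
A spectrum is orthogonal, and it is full by Lemma \ref{lem.full}. So it is separated, and it is closed by Lemma \ref{lem.clos} and maximality.

Conversely, let $\La$ be automatic, orthogonal, full and closed. We combine a cycle argument in the spirit of \cite{LW} with a tail estimate of the kind used in \cite{DHL,AL}. Let $\K$ be the finite family of nonempty sections of $\La$. Its members are closed and separated, and their nonempty sections again belong to $\K$. Put
$$\W=\{(\Ga,y)\in\K\times[0,2]:Q_\Ga(y)=0\}.$$
This set is finite, because $\mh$ has finitely many zeros in every bounded interval.

\medskip
\noindent\textbf{Claim.} \emph{If $(\Ga,y)\in\W$, then $T_n(\Ga,y)\to0$ as $n\to\infty$.}

\medskip
By \eqref{eq.T},
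$$T_{n+c}(\Ga,y)\le\sum_b|\mh_n(y+b)|^2,$$
where $b$ runs over the integers in $[0,N^n)$ with $\Ga_{n,b}\ne\emptyset$ and $\mh_n(y+b)\ne0$. Fix such a $b$. For $1\le j\le n$, let $b_j\in[0,N^j)$ be its residue modulo $N^j$, and put
$$\Ga^j=\Ga_{j,b_j}\in\K,\qquad y_j=(y+b_j)/N^j\in[0,2].$$
Since $\mh_j(y+b_j)\ne0$, \eqref{eq.prod} shows that $(\Ga^j,y_j)\in\W$. Different $b$ give different $y_n$, so the sum has at most $\#\W$ terms.

At most $\#\W$ of the numbers $y_1,\dots,y_n$ are integers. Otherwise $(\Ga^i,y_i)=(\Ga^j,y_j)=(G,z)$ for some $i<j$, with $z\in\Z$. Put $s=j-i$ and $b'=(b_j-b_i)/N^i$. Then $b'+N^sG\subset G$ and $z+b'=N^sz$, whence $N^s(G+z)\subset G+z$. Iterating this inclusion gives $-z\in\overline G=G$. Then $Q_G(z)\ge|\mh(0)|^2=1$, a contradiction.

Choose $0<\sigma<1$ with $|M_\D(y')|\le\sigma$ whenever $(\Ga',y')\in\W$ and $y'\notin\Z$. As $\mh_n(y+b)=\prod_{j=1}^nM_\D(y_j)$, we obtain
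$$T_{n+c}(\Ga,y)\le\#\W\cdot\sigma^{2(n-\#\W)}.$$
The claim follows.

\medskip
Fix $\varepsilon>0$, and choose $n\ge c$ with $T_n<\varepsilon$ on $\W$. On the compact subset of $\K\times[0,2]$ where $T_n\ge\varepsilon$, the function $Q_\Ga(y)$ is positive and lower semicontinuous. So it is bounded below there by some $\eta>0$. Since $T_n\le1$,
\begin{equation}\label{eq.tail}
T_n(\Ga,y)\le\varepsilon+\eta^{-1}Q_\Ga(y),\qquad(\Ga,y)\in\K\times[0,2].
\end{equation}

Let $\xi\in[0,1]$, let $F\subset\La$ be finite, and let $k\ge0$. Fullness gives $T_{k+n}(\La,\xi)=1$. In \eqref{eq.T}, use $T_n\le1$ for the classes $a+N^k\Z$ that meet $F$, and \eqref{eq.tail} for the others. By \eqref{eq.bessel} and \eqref{eq.prod},
$$1\le\sum_{\la\in F}|\mh_k(\xi+\la)|^2+\varepsilon m^c+\eta^{-1}Q_{\La\setminus F}(\xi).$$
Let $k\to\infty$, and then let $F$ increase to $\La$. Since the series $Q_\La(\xi)$ converges, we get $1\le Q_\La(\xi)+\varepsilon m^c$. Hence $Q_\La=1$ on $[0,1]$, and $\La$ is a spectrum.

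Finally, let $\La$ be automatic, orthogonal and full. By Lemma \ref{lem.clos}, the closed full set $\overline\La$ is automatic and orthogonal, so it is a spectrum. Any spectrum containing $\La$ is closed, so it contains $\overline\La$ and hence equals it. \qed

\subsection{Proof of Theorem \ref{th.sr}}
Lemma \ref{lem.full} gives (i)$\Rightarrow$(iii). Under (ii) or (iii), $\La$ is separated and meets finitely many cosets of $\Z$, by Proposition \ref{prop.sep}. If (iii) holds, then $\La$ is closed by Lemma \ref{lem.clos}, and Lemma \ref{lem.cyc} gives (ii). If (ii) holds, then $\La$ is automatic by Lemma \ref{lem.aut} and closed by Lemma \ref{lem.cyc}. Theorem \ref{th.aut} then gives (i). \qed

\subsection{Proof of Theorem \ref{th.fin}}
Put $K=\max\{K_0,\,c+2^{N^c}\}$. The implication (iii)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(ii) follows from Lemma \ref{lem.full}. We prove (ii)$\Rightarrow$(iii).

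\emph{Step 1: types.}
The \emph{type} of $\Ga\subset\Z$ is its image $X\subset\Z/N^c\Z$. The number $\dim V_c(\Ga)$ depends only on $X$, and we denote it by $r(\Ga)$ or $r(X)$. By \eqref{eq.incl}, $\dim V_{c+n}(\Ga)\le m^nr(\Ga)$. Call an orthogonal set $\Ga\subset\Z$ \emph{$n$-balanced} if equality holds. An $(n+1)$-balanced set is $n$-balanced.

A \emph{splitting} of a type $X$ is a tuple of types $(X_0,\dots,X_{N-1})$ such that, with $Y=\bigcup_i(i+NX_i)\subset\Z/N^{c+1}\Z$,
\begin{enumerate}
\item[(a)] $Y$ reduces to $X$ modulo $N^c$;
\item[(b)] $\mh_c(y-y')=0$ whenever $y,y'\in Y$ are incongruent modulo $N$;
\item[(c)] $\sum_ir(X_i)=m\,r(X)$.
\end{enumerate}
Let $\T_0$ be the set of all $2^{N^c}$ types, including the empty one. Let $\T_{n+1}$ consist of those $X\in\T_n$ that have a splitting with all entries in $\T_n$. This sequence is constant from $n=2^{N^c}$ on. Denote its final value by $\T$.

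We show by induction that the type of an $n$-balanced set lies in $\T_n$. Let $\Ga$ be $(n+1)$-balanced. By \eqref{eq.dim},
\begin{align*}
m^{n+1}r(\Ga)&=\sum_i\dim V_{c+n}(\Ga_{1,i})\le m^n\sum_ir(\Ga_{1,i})\\
&=m^n\dim V_{c+1}(\Ga)\le m^{n+1}r(\Ga).
\end{align*}
So equality holds throughout. Thus each $\Ga_{1,i}$ is $n$-balanced, and the types of these sets satisfy (c). They clearly satisfy (a), and they satisfy (b) by Proposition \ref{prop.sep}(i). This completes the induction.

Let $\La$ be as in (ii). It is separated, and \eqref{eq.dim} with $k=0$ gives
$$m^K=\sum_t\dim V_K(\La_{0,t})\le m^{K-c}\sum_tr(\La_{0,t})=m^{K-c}\dim V_c(\La)=m^K .$$
Hence each nonempty $\La_{0,t}$ is $(K-c)$-balanced. Its type $X^t$ therefore lies in $\T$, and $\sum_tr(X^t)=m^c$.

\emph{Step 2: realizing the types by sets of integers.}
For each nonempty $X\in\T$, fix a splitting $(X_i)$ with entries in $\T$. Fix also an index $i(X)$ such that $g(X):=X_{i(X)}$ is nonempty. Define
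$$n_X=\sum_{j=0}^cN^j\,i(g^j(X)),\qquad
\ell_{X,i}=\begin{cases}n_X-Nn_{g(X)},&i=i(X),\\ i,&i\ne i(X).\end{cases}$$
Then $\ell_{X,i}\equiv i\pmod{N^{c+1}}$. Put $\Ga_\emptyset=\emptyset$, and let $(\Ga_X)$ be the smallest family of subsets of $\Z$ with $n_X\in\Ga_X$ and $\ell_{X,i}+N\Ga_{X_i}\subset\Ga_X$. Since $n_X=\ell_{X,i(X)}+Nn_{g(X)}$, we have
\begin{equation}\label{eq.graph}
\Ga_X=\bigcup_{i=0}^{N-1}(\ell_{X,i}+N\Ga_{X_i}).
\end{equation}

By (a) and induction on $j$, the sets $\Ga_X$ and $X$ have the same image modulo $N^j$ for $0\le j\le c$. So $\Ga_X$ has type $X$, and by \eqref{eq.graph} its image modulo $N^{c+1}$ is the set $Y$ of the chosen splitting. Repeated use of \eqref{eq.graph} writes a nonzero difference of $\Ga_X$ as $N^jn$, where $n\notin N\Z$ is a difference of some $\Ga_{X'}$. Then $\mh(N^jn)=\mh(n)=0$ by (b). Thus $\Ga_X$ is orthogonal. The section $(\Ga_X)_{1,i}$ is a translate of $\Ga_{X_i}$, so \eqref{eq.dim}, (c) and induction on $n$ give
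$$\dim V_{c+n}(\Ga_X)=m^nr(X),\qquad n\ge0 .$$

\emph{Step 3: the spectrum.}
Let $\La'=\bigcup_t(t+\Ga_{X^t})$. The sets $\La'$ and $\La$ agree modulo $N^c$, so $\mh_c$ vanishes at every non-integer difference of $\La'$. Hence $\La'$ is separated. By \eqref{eq.dim},
$$\dim V_{c+n}(\La')=m^n\sum_tr(X^t)=m^{c+n},$$
so $\La'$ is full. It is automatic by \eqref{eq.graph} and Lemma \ref{lem.aut}. By Theorem \ref{th.aut} and Lemma \ref{lem.clos}, $\overline{\La'}$ is an automatic spectrum. This proves (iii).

It remains to show that (ii) is decidable. We may translate a set as in (ii) so that it contains $0$. Its elements are distinct modulo $N^K$, so by separation it is orthogonal for $\mu_{K+c}$. This property and $K$-fullness survive reduction modulo $N^{K+c}$. It therefore suffices to examine the finitely many sets consisting of $0$ and zeros of $\mh_{K+c}$ in $[0,N^{K+c})$. Each test is a computation with algebraic numbers. \qed

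\begin{proof}[Proof of Corollary \ref{coro}]
A spectrum of $\mu_k$ gives a unitary matrix with entries $\mu_k(\{x\})^{1/2}e(\la x)$, so all atoms have equal mass. The least atom has mass $m^{-k}$, so the spectrum has $m^k$ elements. It is therefore $k$-full, hence $K$-full, and it is orthogonal for $\mu$. A suitable subset satisfies Theorem \ref{th.fin}(ii).
\end{proof}

\begin{rem}
Orthogonality and fullness in Theorems \ref{th.sr} and \ref{th.aut} are finite conditions on the sections. By the inductions in Steps 1 and 2, an automatic set $\La$ is orthogonal and full exactly when it is $c$-full, $\mh_c$ vanishes at its non-integer differences, and for each of its sections $\Ga$ the types of $\Ga_{1,0},\dots,\Ga_{1,N-1}$ form a splitting of the type of $\Ga$.
\end{rem}

\section{Examples and the modified {\L}aba--Wang conjecture}\label{sec4}

\subsection{Examples}

\begin{exam}\label{ex.afj}
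We recover the criterion of \cite{AFJ}. Take a product-form Hadamard triple with $r=1$, normalized as in \cite{AL} by $0\in\A$, $0\in\B_a$ and $\gcd\bigcup_a(a+\B_a)=1$. Then $\gcd(\D)$ divides $N$, so passing to $\D/\gcd(\D)$ does not affect closedness.

Put $\widetilde\LL=\LL'\oplus N^{-1}\LL''$ and let $\La=\widetilde\LL\oplus N\La\subset N^{-1}\Z$. This set is orthogonal \cite[Lemma 3.2]{AFJ}. It contains a translate of $\widetilde\LL_k$, which is a spectrum of $\mu_k$ \cite{AL}, so it is full. Write $\La=N^{-1}\LL''\oplus\Ga$, where $\Ga=\LL'+N\La\subset\Z$. The elements of $N^{-1}\LL''$ are distinct modulo $\Z$, so $\La$ is closed exactly when $\Ga$ is. Since $\Ga=(\LL'\oplus\LL'')+N\Ga$, Lemma \ref{lem.cyc} turns this into the condition that $-\xi\in\Ga$ for every integral cycle point $\xi$.
\end{exam}

\begin{exam}
Neither fullness nor closedness can be omitted from Theorem \ref{th.aut}. For $N=4$ and $\D=\{0,1,8,9\}$, the set $\Z$ is orthogonal and closed but not $1$-full. For $N=4$, $\D=\{0,1\}$ and $\LL=\{0,6\}$, the set $\bigcup_k\LL_k$ is orthogonal and full, but it omits the point $-2$ of its closure. Nor does the theorem extend to all sets. For the middle-fourth Cantor measure, Dutkay, Han and Sun \cite{DHS} constructed a maximal orthogonal set that is not a spectrum, and their description of maximal sets by binary trees shows that it is full.
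\end{exam}

\subsection{Proof of Theorem \ref{th.ex}}
From now on $N$ and $\D$ are as in Theorem \ref{th.ex}, and $v_p$ is the $p$-adic valuation. The choice between $\E_0$ and $1+\E_1$ acts as a switch that changes the order in which the primes $2,3,5$ must be examined. The design was suggested by the switches studied in the theory of causal order \cite{CDPV}.

Reduction modulo $5^3$ and then $2^6$ shows that the sum defining $\E_0$ is direct. Reduction modulo $3^3$ and then $2^6$ does the same for $\E_1$. Both sets lie in $30\Z$. Hence $m=60$, and $0,1\in\D$.

\begin{lem}\label{lem.zero}
For $\theta\in\Z[1/30]$, we have $M_\D(\theta)=0$ if and only if the valuations of $\theta$ match a row of the following table.
$$\begin{array}{c|ccc}
&v_2&v_3&v_5\\\hline
{\rm R1}&-1&\ge0&\ge0\\
{\rm R2}&-6&\ge-1&\ge-6\\
{\rm R3}&-6&-3&\ge-6\\
{\rm R4}&\ge-6&-3&\ge-1\\
{\rm R5}&\ge-6&-3&-3\\
{\rm R6}&\ge-1&\ge-6&-3
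\end{array}$$
\end{lem}

\begin{proof}
We have $2M_\D(\theta)=M_{\E_0}(\theta)+e(-\theta)M_{\E_1}(\theta)$. If $30\theta\in\Z$, this equals $1+e(-\theta)$, which gives R1. Otherwise $p^2$ divides the order of $e(\theta)$ for some $p\in\{2,3,5\}$. Then $e(\theta)\notin\Q(e(p\theta))$, while both $M_{\E_i}(\theta)$ belong to this field. So $M_\D(\theta)=0$ exactly when both of them vanish.

The mask of $g[p]$ vanishes exactly when $g\theta\in p^{-1}\Z\setminus\Z$. Thus the three factors of each $M_{\E_i}$ vanish on the following valuation patterns:
\begin{align*}
\E_0:&\quad(-6,\,\ge-1,\,\ge-6),\quad(\ge-6,\,-3,\,\ge-6),\quad(\ge-1,\,\ge-6,\,-3);\\
\E_1:&\quad(-6,\,\ge-6,\,\ge-6),\quad(\ge-6,\,-3,\,\ge-1),\quad(\ge-6,\,\ge-6,\,-3).
\end{align*}
The union of the nine intersections is R2--R6.
\end{proof}

\begin{lem}\label{lem.match}
Let $t_2\in3\Z\cup(3\Z-1)\cup\{\infty\}$ and $t_3,t_5\in3\Z\cup\{\infty\}$, not all infinite. Then $(t_2-3j,\,t_3-3j,\,t_5-3j)$ matches a row of the table for some $j\in\Z$.
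\end{lem}

\begin{proof}
Put $s=\min\{t_3,t_5\}$. The following cases are exhaustive.
\begin{itemize}
\item $t_2<s$ and $t_2\in3\Z-1$. Take $3j=t_2+1$ and use R1.
\item $t_2<s$ and $t_2\in3\Z$. Take $3j=t_2+6$ and use R2 or R3.
\item $t_2\ge s=t_3$. Take $3j=s+3$ and use R4 or R5.
\item $t_2>s=t_5$ and $t_3>s$. Then $t_2\ge s+2$. Take $3j=s+3$ and use R6.
\item $t_2=s=t_5<t_3$. Take $3j=s+6$ and use R2 or R3.\qedhere
\end{itemize}
\end{proof}

\begin{prop}\label{prop.spec}
Let $\LL=15^8\big(\tfrac18[2]+4[2]\big)+10^6[3]+6^6[5]$. The closure of $\bigcup_k\LL_k$ is a spectrum of $\mu_{N,\D}$, and it is self-replicating with respect to $(N,\LL)$.
\end{prop}

\begin{proof}
Two different choices of digits in $\LL_k$ have a difference $\delta=\delta_2+\delta_3+\delta_5$, where
$$\delta_2=15^8\sum_{i=0}^{k-1}N^i\Big(\frac{\epsilon_i}8+4\epsilon_i'\Big),\qquad\delta_3=10^6\sum_{i=0}^{k-1}N^i\zeta_i,\qquad\delta_5=6^6\sum_{i=0}^{k-1}N^i\eta_i .$$
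Here $|\epsilon_i|,|\epsilon_i'|\le1$, $|\zeta_i|\le2$ and $|\eta_i|\le4$ are integers, not all zero. Put $t_p=v_p(\delta_p)$. The nonzero terms of $\delta_p$ have distinct $p$-adic valuations. So $t=\min_pt_p$ is finite, and the finite $t_p$ satisfy
\begin{equation}\label{eq.range}
t_2\in\{3i-3,\,3i+2:0\le i<k\},\qquad t_3,t_5\in\{3i:0\le i<k\}.
\end{equation}
Also $v_{p'}(\delta_p)\ge t_p+6$ for $p'\ne p$. It follows that
\begin{equation}\label{eq.min}
\min\{v_p(\delta),t+6\}=\min\{t_p,t+6\},\qquad p=2,3,5.
\end{equation}

Take $j$ from Lemma \ref{lem.match}. Every row has an exact entry, and comparing it with \eqref{eq.range} gives $1\le j\le k$. All entries are at least $-6$, so $3j\le t+6$. The exact entries are negative and the lower bounds are at most $0$. Hence \eqref{eq.min} shows that the valuations of $\delta/N^j$ match the same row. Therefore $\mh_k(\delta)=0$.

Thus $\LL_k$ has $60^k$ elements and is orthogonal for $\mu_k$, so it is $k$-full. Since $0\in\LL$, the set $\bigcup_k\LL_k\subset\frac18\Z$ is self-replicating, orthogonal and full. Now apply Lemma \ref{lem.aut}, Theorem \ref{th.aut} and Lemma \ref{lem.cyc}.
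\end{proof}

Say that a finitely supported probability measure $\nu$ on $\Z$ is \emph{spectral modulo $M$} if the functions in $L^2(\nu)$ that depend only on $x\bmod M$ have an orthonormal basis of characters $e(\theta x)$ with $\theta\in M^{-1}\Z$.

\begin{lem}\label{lem.pf}
If $(R,\E,\LL'\oplus\LL'')$ is a product-form Hadamard triple, then $\delta_\E*\delta_{R\E}*\cdots*\delta_{R^{n-1}\E}$ is spectral modulo $R^n$ for every $n\ge1$.
\end{lem}

\begin{proof}
Write $\E=\bigcup_{a\in\A}(a+R^r\B_a)$. The measure is the law of $X=\sum_{j<n}R^j(a_j+R^rb_j)$, where the pairs $(a_j,b_j)$ are independent, $a_j$ is uniform on $\A$, and $b_j$ is uniform on $\B_{a_j}$. Modulo $R^n$ we have $X\equiv\sum_{j<n}R^jz_j$, where $z_j=a_j$ for $j<r$ and $z_j=a_j+b_{j-r}$ for $j\ge r$. Put $C_j=\LL'$ for $j<r$ and $C_j=\LL'\oplus\LL''$ for $j\ge r$.

Given the variables that occur in $z_0,\dots,z_{j-1}$, the variable $z_j$ is uniform on $\A$ or on $\A\oplus\B_{a_{j-r}}$. In either case this set forms a Hadamard triple with $R$ and $C_j$. Consider two different choices of digits in $\sum_{j<n}R^{-j-1}C_j$. Let $\theta$ be their difference, and let $j$ be the last index at which they differ, say by $\ell-\ell'$. Then
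$$e(\theta X)=e\Big(\theta\sum_{i<j}R^iz_i\Big)\,e\big((\ell-\ell')z_j/R\big),$$
which has conditional mean zero. This gives $\prod_j\#C_j$ orthonormal characters. They form a basis, since $X\bmod R^n$ takes at most $\prod_j\#C_j$ values.
\end{proof}

\begin{prop}\label{prop.nocut}
If $4\mid M$ and $M\mid N^n$, then $\nu_n=\delta_\D*\delta_{N\D}*\cdots*\delta_{N^{n-1}\D}$ is not spectral modulo $M$.
\end{prop}

\begin{proof}
Write $M=2^{e_2}3^{e_3}5^{e_5}$, and note that $\widehat\nu_n(\theta)=\prod_{j=0}^{n-1}M_\D(N^j\theta)$. Put
$$I_2=\{3j+1,\,3j+6:0\le j<n\},\qquad I_3=I_5=\{3j+3:0\le j<n\}.$$
We use the standard digit sets of Coven--Meyerowitz \cite{CM} and {\L}aba \cite{La}, regarded as subsets of $\Z[1/30]/\Z$:
$$\Sigma=\sum_p\sum_{i\in I_p}p^{-i}[p],\qquad
\Sigma_M=\sum_p\sum_{\substack{i\in I_p\\ i\le e_p}}p^{-i}[p],\qquad
C=\sum_p\sum_{\substack{i\notin I_p\\ 1\le i\le e_p}}p^{-i}[p].$$
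Then $\#\Sigma_M\cdot\#C=M$.

The set $\Sigma$ is orthogonal for $\nu_n$. Indeed, let $\theta$ be a nonzero difference of $\Sigma$. For each $p$, either $-v_p(\theta)\in I_p$ or $v_p(\theta)\ge0$. Apply Lemma \ref{lem.match} with $t_p=v_p(\theta)$ in the first case and $t_p=\infty$ in the second. This gives an integer $j$ for which $N^j\theta$ matches a row, and the exact entry of that row forces $0\le j<n$.

On the other hand, Lemma \ref{lem.zero} shows that every zero $\theta\in\Z[1/30]$ of $\widehat\nu_n$ satisfies $-v_p(\theta)\in I_p$ for some $p$. No difference of $C$ has this property. So if $\Sigma'\subset M^{-1}\Z/\Z$ is orthogonal for $\nu_n$, the sum $\Sigma'+C$ is direct, and $\#\Sigma'\le\#\Sigma_M$.

Suppose that $\nu_n$ is spectral modulo $M$. By this bound, $\Sigma_M$ itself gives an orthonormal basis for the functions of $x\bmod M$. If $i\in I_p$ and $i>e_p$, then $p^{-i}\in\Sigma\setminus\Sigma_M$. Its character is orthogonal to this basis, so
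\begin{equation}\label{eq.cut}
\widehat\nu_n(p^{-i}+\theta)=0\quad\text{for all }\theta\in M^{-1}\Z .
\end{equation}
For $0\le j<n$, consider the three numbers
$$5^{-3j-3}+2^{-3j-2},\qquad 3^{-3j-3}+5^{-3j-2},\qquad 2^{-3j-6}+3^{-3j-2}.$$
The exact entries of the table show that only the factor $M_\D(N^j\,\cdot)$ of $\widehat\nu_n$ could vanish at one of them. After multiplication by $N^j$, their valuations are
$$(-2,\,\ge0,\,-3),\qquad(\ge0,\,-3,\,-2),\qquad(-6,\,-2,\,\ge0),$$
and none of these matches a row. So $\widehat\nu_n$ is nonzero at all three numbers. By \eqref{eq.cut},
$$e_2\ge3j+2\ \Longrightarrow\ e_5\ge3j+3\ \Longrightarrow\ e_3\ge3j+3\ \Longrightarrow\ e_2\ge3j+6 .$$
Starting from $e_2\ge2$ and applying this for $j=0,\dots,n-1$, we obtain $e_2\ge3n+3$. But $M\mid N^n$ gives $e_2\le3n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.ex}]
Proposition \ref{prop.spec} gives the spectrum. By Lemma \ref{lem.full}, $\#\D_k=60^k$, so $\nu_k=\delta_{\D_k}$. Suppose that $(N^k,\alpha\D_k+\beta)$ belongs to a product-form Hadamard triple. Since $0,1\in\D_k$, both $\alpha$ and $\beta$ are integers. By Lemma \ref{lem.pf}, the image of $\nu_{kn}$ under $x\mapsto\alpha x$ is spectral modulo $N^{kn}$ for every $n$. Equivalently, $\nu_{kn}$ is spectral modulo
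$$M=N^{kn}/\gcd(\alpha,N^{kn}).$$
For large $n$ we have $4\mid M$, which contradicts Proposition \ref{prop.nocut}.
\end{proof}

\end{document}
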